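\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\EO}{\mathrm{EO}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{All minimum cuts of a symmetric submodular function\\ with nearly quadratically many oracle calls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a deterministic algorithm that finds all minimum cuts of a symmetric submodular function on \(n\) elements, in the form of Cunningham's canonical decomposition. It uses \(O(n^2\log^2n)\) value-oracle calls and \(O(n^3\log^3n)\) other operations. The previous bound was \(O(n^3)\) calls, which was also the best deterministic bound for finding one minimum cut. We show that \(\Omega(n^2)\) calls are necessary, even with randomization.
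\end{abstract}

\section{Introduction}\label{sec:introduction}

Suppose a symmetric submodular function \(f:2^V\to\R\) with \(|V|=n\ge2\) is accessible through a value oracle. A minimum cut is a partition \((S,V\setminus S)\) into nonempty sides with \(f(S)\) as small as possible. There can be exponentially many, and to find all of them means to compute the canonical decomposition \cite{cunningham1983,cunninghamEdmonds1980}, which describes them in linear space.

Queyranne's algorithm \cite{queyranne1998} returns one minimum cut after \(O(n^3)\) oracle calls. Xu \cite{xu2026}, building on Chekuri and Xu \cite{chekuri2018}, returns all of them within the same bound. Randomization was known to help for a single cut. The isolating-cut reduction \cite{li2020,chekuri2021,mukhopadhyay2021}, combined with the submodular minimization algorithm of Ene and Nguyen \cite{ene2026}, takes \(n^2\log^{O(1)}n\) calls. Fox and Woodruff \cite{fox2026} record that no deterministic algorithm with \(o(n^3)\) calls was known, even for one cut. We determine the number of calls needed for all cuts up to a factor \(O(\log^2n)\).

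\begin{theorem}\label{thm:main}
A deterministic algorithm finds all minimum cuts of a symmetric submodular function on \(n\) elements using \(O(n^2\log^2n)\) oracle calls and \(O(n^3\log^3n)\) other operations.
\end{theorem}

\begin{theorem}\label{thm:lower}
For \(n\ge5\), finding all minimum cuts requires \(\binom n2\) oracle calls in the worst case for a deterministic algorithm, and \(\frac13\binom n2\) for a randomized algorithm that is correct with probability at least \(2/3\).
\end{theorem}

Operations are exact arithmetic operations and comparisons, and include the cost of writing down the queried sets. If a call takes time \(\EO\), the running time drops from \(O(n^3\EO)\) to \(O(n^2\log^2n\cdot\EO+n^3\log^3n)\). This is an improvement once \(\EO\) grows faster than \(\log^3n\). It is optimal up to logarithmic factors when \(\EO=\Omega(n)\), as it is when the oracle reads an \(n\)-bit input. If calls have unit cost, Xu's \(O(n^3)\) time bound remains smaller. We leave open subcubic time in that model, and the removal of the factor \(\log^2n\).

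Our algorithm repeatedly halves a set of terminals, computes a minimum cut between the halves, and keeps the half on the larger side. After \(\lceil\log_2n\rceil\) rounds, this yields disjoint parts of size at most \(n/2\) on which we can recurse. Halving terminals also appears in Kolmogorov's ordered cuts \cite{kolmogorov2022}, and the way we use the parts resembles the sweep of Hao and Orlin \cite{hao1994}. Keeping the half on the larger side is what lets us avoid random sampling. For graphs and hypergraphs, He, Huang and Saranurak \cite{he2024} give a randomized reduction from all minimum cuts to maximum flows.

To combine the recursive solutions we need more than one minimizer of a submodular function. Call a chain \(C_0\subsetneq\dots\subsetneq C_\ell\) of minimizers \emph{complete} if every minimizer is the union of \(C_0\) and some of the differences \(C_j\setminus C_{j-1}\).

\begin{theorem}\label{thm:chain}
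A deterministic algorithm finds a complete chain of minimizers of a submodular function on \(m\ge2\) elements using \(O(m^2\log m)\) oracle calls and \(O(m^3\log^2m)\) other operations.
\end{theorem}

Jiang \cite{jiang2022} finds one minimizer with \(O(m^2\log m)\) calls in exponential time. Ene and Nguyen \cite{ene2026} do so with \(m^3\log^{O(1)}m\) operations using randomization, or with \(m^{\omega+1}\log^{O(1)}m\) operations deterministically, where \(\omega\) is the matrix multiplication exponent. Theorem~\ref{thm:chain} attains the nearly cubic bound deterministically, using only rank-one matrix updates.

Section~\ref{sec:reduction} derives Theorem~\ref{thm:main} from Theorem~\ref{thm:chain}. Sections~\ref{sec:chain} and~\ref{sec:lower} prove Theorems~\ref{thm:chain} and~\ref{thm:lower}.

\section{Preliminaries}\label{sec:preliminaries}

We abbreviate \(X\cup\{v\}\) and \(X\setminus\{v\}\) to \(X+v\) and \(X-v\). The indicator vector of \(X\) is \(\one_X\), and \(x(X)=\ip{x}{\one_X}\). A set function \(h\) is \emph{submodular} if always \(h(X\cap Y)+h(X\cup Y)\le h(X)+h(Y)\), and \emph{symmetric} if complementary sets have equal values. For an ordering \(w_1,\ldots,w_k\) of the ground set with prefixes \(P_i=\{w_1,\ldots,w_i\}\), the \emph{greedy vector} is given by \(x(w_i)=h(P_i)-h(P_{i-1})\). If \(h\) is submodular, then \(x(X)\le h(X)-h(\varnothing)\) for every \(X\) \cite{edmonds1970}.

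\emph{Contracting} a set means treating it as one element, and preserves symmetry and submodularity. Two sets \emph{overlap} if they intersect and neither contains the other. A family without overlapping members is \emph{laminar}. Two cuts \emph{cross} if each side of one meets both sides of the other. Equivalently, for any fixed element \(r\), their sides avoiding \(r\) overlap.

A \emph{split} is a minimum cut with at least two elements on each side. It is \emph{good} if it crosses no split. For \(n\ge3\), a family of pairwise noncrossing splits corresponds to a tree with leaf set \(V\), whose internal nodes have degree at least three and whose edges between internal nodes give the splits. The \emph{branches} at an internal node are the leaf sets of the components left by deleting it.

We use the decomposition theorem \cite{cunningham1983,cunninghamEdmonds1980} in the following form. In the tree of good splits, every other split partitions the branches at one node. At a node of degree \(d\ge4\), consider the unions of at least \(2\) and at most \(d-2\) branches. One of three cases holds:
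\begin{itemize}
\item none of these unions is a side of a split (the node is \emph{prime});
\item all of them are (the node is \emph{brittle});
\item exactly those consecutive in some cyclic order of the branches are (the node is \emph{semibrittle}).
\end{itemize}
The \emph{canonical decomposition} consists of this tree, the node types and cyclic orders, and the list of singletons that are sides of minimum cuts. The theorem is usually stated when every cut has value greater than \(f(\varnothing)\). Adding \(1\) to the value of every nonempty proper subset ensures this, and preserves symmetry, submodularity and the minimum cuts.

\section{The algorithm and its proof}\label{sec:reduction}

Throughout this section \(f\) is symmetric and submodular. For \(Y\subseteq U\subsetneq V\), say that \(Y\) is \emph{stable in \(U\)} if \(f(X)\ge f(Y)\) whenever \(Y\subseteq X\subseteq U\). In that case every \(S\subseteq U\) satisfies
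\begin{equation}\label{eq:stable}
f(S)-f(S\cap Y)\ge f(S\cup Y)-f(Y)\ge0.
\end{equation}

\begin{lemma}\label{lem:partition}
With \(k\le\lceil\log_2n\rceil\) submodular minimizations, we can find an element \(r\) and a partition of \(V-r\) into possibly empty sets \(Y_1,\ldots,Y_k\) such that each \(Y_i\) has size at most \(n/2\) and is stable in \(U_i=Y_1\cup\dots\cup Y_i\).
\end{lemma}

\begin{proof}
Put \(T_0=V\). While \(|T_{i-1}|>1\), divide \(T_{i-1}\) into sets \(A\) and \(B\) whose sizes differ by at most one. Find a cut of least value that has \(A\) on one side and \(B\) on the other, by minimizing \(X\mapsto f(A\cup X)\) over \(X\subseteq V\setminus T_{i-1}\). Let \(X_i\) be a side of size at most \(n/2\), and put \(T_i=T_{i-1}\setminus X_i\). Thus \(T_i\) is \(A\) or \(B\). By symmetry, \(X_i\) minimizes \(f\) among the sets containing \(T_{i-1}\setminus T_i\) and avoiding \(T_i\).

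The process ends with \(T_k=\{r\}\) for some \(k\le\lceil\log_2n\rceil\). The sets \(X_i\) avoid \(r\) and cover \(V-r\), so the sets \(Y_i=X_i\setminus\bigcup_{j>i}X_j\) partition \(V-r\).

Let \(Y_i\subseteq X\subseteq U_i\). Since \(T_i\subseteq\{r\}\cup\bigcup_{j>i}X_j\), the set \(X\) avoids \(T_i\), and hence \(f(X\cup X_i)\ge f(X_i)\). Every \(Y_j\) with \(j<i\) avoids \(X_i\), so \(X\cap X_i=Y_i\). Submodularity now gives \(f(X)\ge f(Y_i)\).
\end{proof}

This already suffices to find one minimum cut. Let \(S\) be the side of a minimum cut avoiding \(r\), and take the largest \(i\) such that \(S\) meets \(Y_i\). Then \(S\subseteq U_i\), so \(S\cap Y_i\) is a side of a minimum cut by \eqref{eq:stable}. For nonempty \(Y_i\), let \(f_i\) be \(f\) with \(V\setminus Y_i\) contracted. The minimum cut value of \(f\) is then the least of the minimum cut values of the \(f_i\).

To find all cuts, fix a number \(\lambda\) such that every cut has value at least \(\lambda\). A \emph{\(\lambda\)-set} is a nonempty proper subset of \(V\) of value \(\lambda\). By submodularity, the union of two intersecting \(\lambda\)-sets is a \(\lambda\)-set unless it is \(V\). A laminar family of \(\lambda\)-sets contained in \(U\) is \emph{maximal in \(U\)} if every other \(\lambda\)-set contained in \(U\) overlaps a member.

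\begin{lemma}\label{lem:merge}
Let \(Y\) and \(W\) be disjoint with \(Y\cup W\ne V\), and let \(Y\) be stable in \(Y\cup W\). Given laminar families \(\cL_Y\) and \(\cL_W\) that are maximal in \(Y\) and in \(W\), we can find one that is maximal in \(Y\cup W\). This takes one complete chain on at most \(|W|\) elements, \(O(n^2)\) further calls, and \(O(n^3)\) further operations.
\end{lemma}

\begin{proof}
Call \(X\subseteq W\) \emph{whole} if it contains or avoids each member of \(\cL_W\). After contracting the inclusionwise maximal members of \(\cL_W\), the function \(g(X)=f(Y\cup X)\) on whole sets is a submodular function on at most \(|W|\) elements. By stability, \(\varnothing\) minimizes it. Compute a complete chain \(\varnothing=C_0\subsetneq\dots\subsetneq C_\ell\) of its minimizers, and put \(D_j=C_j\setminus C_{j-1}\).

For each inclusionwise maximal member \(K\) of \(\cL_Y\), define
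\[
\cD_K=\{X\subseteq W: X\text{ is whole and }f(K\cup X)=\lambda\}.
\]
This family contains \(\varnothing\) and is closed under union, so it has a largest member \(M_K\). For \(X\in\cD_K\), applying \eqref{eq:stable} to \(S=K\cup X\) gives \(f(Y\cup X)=f(Y)\). Thus each member of \(\cD_K\) minimizes \(g\), and is a union of sets \(D_j\). Submodularity and stability give
\[
f\bigl(K\cup(M_K\cap C_j)\bigr)\le f(K\cup M_K)+f(Y\cup C_j)-f(Y\cup M_K\cup C_j)\le\lambda.
\]
Hence each \(S_{K,j}=K\cup(M_K\cap C_j)\) is a \(\lambda\)-set. It follows that \(D_j\subseteq M_K\) exactly when \(f(S_{K,j-1}\cup D_j)=\lambda\). Starting from \(S_{K,0}=K\), we can therefore compute all the sets \(S_{K,j}\) with one call each, for at most \(|Y||W|\) calls in total. Let \(\cL\) consist of these sets together with \(\cL_Y\cup\cL_W\).

We first check that \(\cL\) is laminar. Each \(S_{K,j}\) contains or avoids every member of \(\cL_Y\cup\cL_W\), and for fixed \(K\) these sets form a chain. Suppose \(M_K\) meets \(M_{K'}\) for some \(K'\ne K\). Then \(K\cup M_K\cup K'\cup M_{K'}\) is a \(\lambda\)-set, and by \eqref{eq:stable} so is \(K\cup K'\). The latter overlaps no member of \(\cL_Y\), so it belongs to \(\cL_Y\), contrary to the choice of \(K\).

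For maximality, let \(S\subseteq Y\cup W\) be a \(\lambda\)-set overlapping no member of \(\cL\). If \(S\) lies in \(Y\) or in \(W\), then \(S\in\cL_Y\cup\cL_W\). Otherwise \(S\) contains or avoids each member of \(\cL_Y\cup\cL_W\). By \eqref{eq:stable}, \(S\cap Y\) is a \(\lambda\)-set. It therefore belongs to \(\cL_Y\), where it is an inclusionwise maximal member \(K\). Then \(S\setminus Y\in\cD_K\), so \(S\) is the union of \(K\) and some of the sets \(D_j\subseteq M_K\). Since \(S\) meets every \(S_{K,j}\), it is comparable with all of them. This chain runs from \(K\) to \(K\cup M_K\), adding at most one \(D_j\) at a time, so \(S\) is one of its members.
\end{proof}

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.92\textwidth}\small
\begin{tabbing}
\quad\=\quad\=\kill
\textsc{NoncrossingCuts}\((f,\lambda)\)\\
if \(|V|=2\), return the only cut if its value is \(\lambda\), and no cut otherwise.\\
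Compute \(r,Y_1,\ldots,Y_k\) by Lemma~\ref{lem:partition}, and set \(\cL\gets\varnothing\).\\
for \(i=1,\ldots,k\) with \(Y_i\ne\varnothing\)\\
\>\(\cL_i\gets\) the sides contained in \(Y_i\) of the cuts in \textsc{NoncrossingCuts}\((f_i,\lambda)\).\\
\>\(\cL\gets\) the family that Lemma~\ref{lem:merge} builds from \(\cL_i\) and \(\cL\), with \(Y=Y_i\) and \(W=U_{i-1}\).\\
return the cuts with a side in \(\cL\).
\end{tabbing}
\end{minipage}}
\caption{Finding a maximal noncrossing family of cuts of value \(\lambda\). Here \(U_0=\varnothing\).}
\label{fig:cuts}
\end{figure}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First compute the minimum cut value \(\lambda\) by recursing on the functions \(f_i\), stopping at two elements. Then run the algorithm in Figure~\ref{fig:cuts}. By induction on \(n\), it returns a maximal noncrossing family of cuts of value \(\lambda\). Indeed, the recursive call makes \(\cL_i\) maximal in \(Y_i\), Lemma~\ref{lem:merge} makes \(\cL\) maximal in \(U_i\) after round \(i\), and \(U_k=V-r\).

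In either recursion, an instance on \(q\ge3\) elements applies Theorem~\ref{thm:chain} \(O(\log q)\) times. Outside its recursive calls, it uses \(O(q^2\log^2q)\) oracle calls and \(O(q^3\log^3q)\) operations. Its subinstances have sizes \(q_i=|Y_i|+1\), where
\[
\sum_i(q_i-1)=q-1
\qquad\text{and}\qquad
q_i-1\le\lfloor q/2\rfloor\le\tfrac23(q-1).
\]
So the sums of \((q-1)^2\) and of \((q-1)^3\) over a level of the recursion decrease geometrically. Expanding a queried set to the original ground set costs \(O(n)\) operations. The totals are \(O(n^2\log^2n)\) calls and \(O(n^3\log^3n)\) operations.

It remains to pass to the canonical decomposition, which we do by undoing the extra splits, as in \cite{chekuri2018}. The family found contains every good split. Its tree therefore arises from the tree of good splits by expanding brittle and semibrittle nodes into subtrees. Every node of such a subtree has degree three. Otherwise the union of two of its branches, chosen to be consecutive in the semibrittle case, would give a new split crossing no member of the family.

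Consider an edge whose ends both have degree three, with other branches \(A,B\) at one end and \(C,D\) at the other. If the edge lies in one of these subtrees, then \(A\cup C\) or \(A\cup D\) is a \(\lambda\)-set. Conversely, if either is a \(\lambda\)-set, the split of the edge is not good. Two calls per edge thus identify the edges to contract.

At each resulting node of degree at least four, join two branches if their union has value \(\lambda\). The graph obtained is empty, complete, or a cycle, according as the node is prime, brittle, or semibrittle. In the last case it gives the cyclic order. Finally, evaluate all singletons. The degrees sum to \(O(n)\), so these steps take \(O(n^2)\) calls and \(O(n^3)\) operations.
\end{proof}

\section{Finding a complete chain}\label{sec:chain}

We combine cutting planes with implications between elements. Such implications were used by Iwata, Fleischer and Fujishige \cite{iwata2001}, and together with cutting planes in \cite{lee2015,dadush2021}. As in Ene and Nguyen \cite{ene2026}, one run of the cutting-plane method continues through all contractions. Our method discards old cuts, as do the barrier methods of Vaidya \cite{vaidya1996} and Atkinson and Vaidya \cite{atkinson1995}, but its potential is a sum of squares. Its rank-one updates and determinant estimate are of the kind used for the online Newton step \cite{hazan2007}.

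\subsection{The cutting-plane method}

After \(t\) updates, the state consists of a center \(c\in\R^m\), vectors \(a_1,\ldots,a_t\), affine functions \(\rho_1,\ldots,\rho_t\), and a set \(J\subseteq\{1,\ldots,t\}\) of \emph{live} indices. Initially \(c=0\) and \(t=0\). The following quantities always refer to the current state:
\[
H=I+\sum_{j\in J}a_ja_j^{\mathsf T},\qquad N=m+t,\qquad R=11N^2,\qquad \delta=\frac1{2R}.
\]
Write \(\|p\|_H^2=p^{\mathsf T}Hp\) and \(\|z\|_*^2=z^{\mathsf T}H^{-1}z\). For a nonzero vector \(z\), the procedure \(\textsc{Update}(z)\) has three steps.
\begin{enumerate}
\item Increase \(t\). Let \(a_t\) be a positive multiple of \(z\) with \(1/16\le\|a_t\|_*\le1/8\). Define \(\rho_t(p)=1+\ip{a_t}{p-c}\), using the present value of \(c\).
\item Add \(t\) to \(J\). With the new \(H\), replace \(c\) by \(c-H^{-1}a_t\).
\item Remove from \(J\) every \(j\) with \(\rho_j(c)\le1/4\).
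\end{enumerate}
Call the update \emph{admissible} for \(y\in\{0,1\}^m\) if, just before it,
\[
\ip{z}{y-c}\le\|z\|_*\qquad\text{and}\qquad\delta^2\|z\|_\infty\le\|z\|_*.
\]

\begin{lemma}\label{lem:cutting}
Suppose all updates so far are admissible for \(y\in\{0,1\}^m\). Then
\begin{equation}\label{eq:radius}
|\ip{z}{y-c}|\le R\|z\|_*\qquad\text{for all }z\in\R^m.
\end{equation}
Moreover, \(t=O(m\log m)\), and the updates take \(O(m^3\log^2m)\) operations in total.
\end{lemma}

\begin{proof}
For live \(j\), put \(\beta_j=\rho_j(c)\). For other \(j\), let \(\beta_j\) be the value of \(\rho_j(c)\) when \(j\) was removed.

Consider an update with vector \(a\) and function \(\rho\). Let \(c,H\) be the values before step~2, let \(c',H'\) be those after it, and put \(s=\|a\|_*^2\le1/64\), measured in \(H\). Then \(c'=c-H^{-1}a/(1+s)\) and \(\rho(c')=1/(1+s)>1/4\). An older live index \(j\) has \(\|a_j\|_*\le1\), because \(H\succeq a_ja_j^{\mathsf T}\). So \(\rho_j(c)\) changes by at most \(\|a_j\|_*\|a\|_*\le1/8\). Consequently, after every update,
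\[
\beta_j>\tfrac14\quad(j\in J),\qquad \tfrac18<\beta_j\le\tfrac14\quad(j\notin J).
\]

Completing the square gives
\[
\|p-c\|_H^2+\rho(p)^2=\|p-c'\|_{H'}^2+\frac1{1+s}\qquad\text{for all }p.
\]
For live \(j\) we have \(\ip{a_j}{p-c}=\rho_j(p)-\beta_j\). Thus removing \(j\) subtracts \((\rho_j(p)-\beta_j)^2\) from \(\|p-c\|_H^2\). By induction on \(t\), there is a number \(\mu\ge64t/65\) such that
\[
\|p\|_2^2+\sum_{j\le t}\rho_j(p)^2=\mu+\|p-c\|_H^2+\sum_{j\notin J}(\rho_j(p)-\beta_j)^2\qquad\text{for all }p.
\]
Setting \(p=y\) and expanding \(H\), we obtain
\begin{equation}\label{eq:potential}
\mu+\|y-c\|_2^2=\|y\|_2^2+\sum_{j\le t}\theta_j,\qquad\text{where }\theta_j=\beta_j\bigl(2\rho_j(y)-\beta_j\bigr).
\end{equation}
Admissibility gives \(\rho_j(y)\le9/8\), so \(\theta_j\le\beta_j(9/4-\beta_j)\). This is less than \(2\) for every \(j\), and at most \(1/2\) for \(j\notin J\). Hence \(64t/65\le m+t/2+2|J|\), and so
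\begin{equation}\label{eq:steps}
t\le3m+5|J|.
\end{equation}

To bound \(|J|\), take \(j\in J\) and put \(G_j=I+\sum_{i\in J,\,i<j}a_ia_i^{\mathsf T}\). All indices in this sum were live when \(a_j\) was chosen, so the matrix \(H\) at that time dominated \(G_j\). Therefore \(a_j^{\mathsf T}G_j^{-1}a_j\ge1/256\), and the matrix determinant lemma gives \(\det H\ge(257/256)^{|J|}\). On the other hand, admissibility gives \(\|a_j\|_\infty=O(N^4)\), so \(\det H\le(\operatorname{tr}H)^m=N^{O(m)}\). Thus \(|J|=O(m\log(m+t))\). With \eqref{eq:steps}, this yields \(t=O(m\log m)\).

Next, \eqref{eq:potential} and \(\theta_j<2\) imply that \(\|y-c\|_2^2\le2N\) and that every \(\theta_j\ge-2N\). For live \(j\), dividing by \(\beta_j>1/4\) gives \(\beta_j-2\rho_j(y)\le8N\). Since \(\rho_j(y)\le9/8\), we get \(-9/8\le\beta_j-\rho_j(y)\le10N\). Hence
\[
\|y-c\|_H^2\le2N+100N^2t\le R^2,
\]
and \eqref{eq:radius} follows from the Cauchy--Schwarz inequality.

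We maintain \(H^{-1}\) by the Sherman--Morrison formula, at a cost of \(O(m^2)\) per insertion or removal. Each index is removed at most once. The tests in step~3 cost \(O(m|J|)=O(m^2\log m)\) per update. After normalizing \(\|z\|_\infty=1\), we have \(\delta^2\le\|z\|_*\le\sqrt m\), so \(O(\log N)\) doublings or halvings give \(a_t\). Norms can be compared through their squares.
\end{proof}

\subsection{Implications from one greedy vector}

Let \(h\) be submodular on a set \(A\) of \(k\) elements. Introduce two symbols \(\top,\bot\), and extend the center \(c\) and every indicator vector \(y\) by \(c_\top=y_\top=1\) and \(c_\bot=y_\bot=0\). Let \(u,v\in A\cup\{\top,\bot\}\) be distinct, with at least one in \(A\). We call \(v\to u\) a \emph{near implication} if \(c_u-c_v\le\delta\) and \(y_v\le y_u\) for the indicator \(y\) of every minimizer of \(h\).

Suppose \(c_w\in[0,1]\) for all \(w\in A\). Order \(A\) as \(w_1,\ldots,w_k\) by nonincreasing \(c\), with prefixes \(P_i\) and greedy vector \(x\). Put \(w_0=\top\), \(w_{k+1}=\bot\), and \(\alpha_i=c_{w_i}-c_{w_{i+1}}\). The \(\alpha_i\) are nonnegative and sum to one. For any minimizer \(S\), summation by parts gives
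\begin{equation}\label{eq:gap}
\ip{x}{c-\one_S}=\sum_{i=0}^k\alpha_i\bigl(h(P_i)-h(S)\bigr)+\bigl(h(S)-h(\varnothing)-x(S)\bigr),
\end{equation}
and every term on the right is nonnegative.

\begin{lemma}\label{lem:implication}
Suppose \(M=\|x\|_\infty>0\), \(0<\delta<1/k\), and \(\ip{x}{c-\one_S}\le\delta M/2\) for every minimizer \(S\). Then a near implication can be found with \(O(k)\) oracle calls.
\end{lemma}

\begin{proof}
Replacing \(h(X)\) by \(h(A\setminus X)\), replacing \(c\) by \(\one_A-c\), and reversing the order negates \(x\) and preserves the hypotheses. Near implications of the new instance give near implications of the old one, by reversing the arrow and exchanging \(\top\) with \(\bot\). So we may assume that \(x(v)=-M\) for some \(v=w_q\).

Compute \(d_j=h(P_j+v)-h(P_j)\) for \(0\le j<q\). These numbers are nonincreasing, and \(d_{q-1}=-M\). If \(d_0<0\), then adding \(v\) to any set lowers its value, so \(\top\to v\) is a near implication.

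Otherwise let \(i<q-1\) be the largest index with \(d_i\ge-M/2\). For \(i<j<q\) and any minimizer \(S\), we have \(h(P_j)-h(S)\ge-d_j>M/2\). By \eqref{eq:gap},
\[
c_{w_{i+1}}-c_v=\sum_{i<j<q}\alpha_j\le\delta.
\]
Since \(d_i-d_{q-1}\ge M/2\), some \(j\) with \(i<j<q\) has \(d_{j-1}-d_j\ge M/(2k)>\delta M/2\). Put \(u=w_j\), so that \(c_u-c_v\le\delta\).

Suppose a minimizer \(S\) contains \(v\) but not \(u\). Let \(x'\) be the greedy vector after moving \(v\) to the front of the order. For each \(1\le l<q\), this move transfers \(d_{l-1}-d_l\ge0\) from coordinate \(w_l\) to coordinate \(v\). Therefore
\[
h(S)-h(\varnothing)-x(S)\ge x'(S)-x(S)\ge d_{j-1}-d_j>\delta M/2,
\]
which contradicts \eqref{eq:gap}. So \(v\to u\) is a near implication.
\end{proof}

\subsection{The chain algorithm}

Let \(g\) be the given submodular function on \(m\) elements. We maintain a partition of its ground set into \emph{blocks}. Two blocks \(B_\top,B_\bot\), initially empty, have representatives \(\top,\bot\). Every other block \(B_w\) is represented by one of its elements \(w\), and \(A\) is the set of these representatives. Initially each element forms its own block. For \(X\subseteq A\), put
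\[
B(X)=B_\top\cup\bigcup_{w\in X}B_w,\qquad h(X)=g(B(X)).
\]
When two blocks merge, the union keeps one of their representatives, with \(\top\) or \(\bot\) taking priority. The cutting-plane method stays in \(\R^m\) throughout. Greedy vectors of \(h\) are padded with zeros. We write \(e_w\) for the unit vector of \(w\), and set \(e_\top=e_\bot=0\).

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.92\textwidth}\small
\begin{tabbing}
\quad\=\quad\=\quad\=\kill
\textsc{CompleteChain}\((g)\)\\
repeat\\
\>if some \(w\in A\) has \(c_w>1\), set \((v,u)\gets(w,\top)\).\\
\>else if some \(w\in A\) has \(c_w<0\), set \((v,u)\gets(\bot,w)\).\\
\>else\\
\>\>Order \(A\) by nonincreasing \(c\), and compute the greedy vector \(x\) of \(h\).\\
\>\>if \(x=0\), return the sets \(B(P_0),\ldots,B(P_{|A|})\).\\
\>\>if \(\|x\|_*\ge\delta^2\|x\|_\infty\), call \(\textsc{Update}(x)\) and begin the next iteration.\\
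\>\>Find a near implication \(v\to u\) by Lemma~\ref{lem:implication}.\\
\>if \(\|e_v-e_u\|_*\ge\delta\), call \(\textsc{Update}(e_v-e_u)\).\\
\>else merge \(B_u\) and \(B_v\).
\end{tabbing}
\end{minipage}}
\caption{Finding a complete chain of minimizers.}
\label{fig:chain}
\end{figure}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
We show that the algorithm in Figure~\ref{fig:chain} maintains two invariants. Every minimizer of \(g\) has the form \(B(S)\) with \(S\subseteq A\), and every update is admissible for the indicator of every minimizer of \(g\). By the first invariant, the minimizers of \(h\) correspond exactly to those of \(g\), and corresponding indicators agree on \(A\). Let \(y\) be the indicator of any minimizer of \(g\).

If \(\textsc{Update}(x)\) is called, it is admissible because \(\ip{x}{y-c}\le0\) by \eqref{eq:gap}. If \(x\ne0\) fails the test for that update, then \eqref{eq:radius} gives
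\[
\ip{x}{c-y}\le R\|x\|_*<R\delta^2\|x\|_\infty=\delta\|x\|_\infty/2.
\]
Since \(\delta<1/m\), Lemma~\ref{lem:implication} applies. The pairs chosen when \(c_w\notin[0,1]\) are also near implications.

Thus \(v\to u\) is a near implication whenever the last two lines are reached. For \(z=e_v-e_u\), we have
\[
\ip{z}{y-c}=(y_v-y_u)+(c_u-c_v)\le\delta.
\]
If \(\|z\|_*\ge\delta\), the update is admissible, as \(\|z\|_\infty=1\). Otherwise \eqref{eq:radius} gives
\[
0\le y_u-y_v=(c_u-c_v)-\ip{z}{y-c}\le\delta+R\delta<1.
\]
Hence \(y_u=y_v\), and the merge preserves the first invariant.

Each iteration before the last performs an update or reduces \(|A|\). By Lemma~\ref{lem:cutting}, there are \(O(m\log m)\) iterations. Apart from the update, each uses \(O(m)\) calls and \(O(m^2)\) operations, which gives the stated bounds.

At termination \(x=0\), which includes the case \(A=\varnothing\). Then \(h(X)\ge h(\varnothing)\) for all \(X\), with equality at every prefix. So the returned sets minimize \(g\). Their consecutive differences are the blocks \(B_w\) with \(w\in A\), and the chain is complete by the first invariant.
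\end{proof}

\section{The lower bound}\label{sec:lower}

We hide one parallel pair in a matroid of rank two.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let \(\varphi_0(X)=\min\{|X|,2\}\). For a two-element set \(P\), let \(\varphi_P\) agree with \(\varphi_0\) except that \(\varphi_P(P)=1\). This is the rank function of the loopless rank-two matroid whose only parallel pair is \(P\). The functions
\[
f_0(X)=\varphi_0(X)+\varphi_0(V\setminus X)-2,\qquad f_P(X)=\varphi_P(X)+\varphi_P(V\setminus X)-2
\]
are therefore symmetric and submodular.

For \(n\ge5\), the minimum cuts of \(f_0\) are the \(n\) cuts with a singleton side, of value \(1\). The function \(f_P\) differs from \(f_0\) only at \(P\) and \(V\setminus P\), where its value is \(1\). It has one more minimum cut, so the correct outputs for \(f_0\) and \(f_P\) differ.

With the same random choices, an algorithm behaves identically on \(f_0\) and \(f_P\) until it queries \(P\) or \(V\setminus P\). On input \(f_0\), a deterministic algorithm must therefore make such a query for every \(P\). A randomized algorithm that is correct with probability at least \(2/3\) must do so with probability at least \(1/3\) for every \(P\). As \(n\ge5\), a query serves at most one pair. Summing over the \(\binom n2\) pairs proves both bounds.
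\end{proof}

\end{document}
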